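\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{H_{\mathcal{H}}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\reg}{reg}

\title[Deformation types in the symplectic class of a Fano manifold]{Infinitely many deformation types in the symplectic class of a Fano manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the symplectic structure of a rationally connected variety does not determine it up to finitely many deformation types. More precisely, we construct a Fano manifold which is symplectic deformation equivalent to infinitely many smooth projective rational varieties, no two of which are deformation equivalent. All their cohomology is algebraic. They are distinguished by regulators of elements of $K_3(\CC)$, which appear in the mixed Hodge structures of their universal torsors.
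\end{abstract}

\maketitle

\section{Introduction}

This paper compares two equivalence relations on smooth complex projective varieties. We begin by stating them.

\begin{defn}
\emph{Deformation equivalence} is the equivalence relation generated by being fibers of a proper holomorphic submersion over a disc, all of whose fibers are K\"ahler.
\end{defn}

In particular, all members of a smooth projective family over a connected base are deformation equivalent.

\begin{defn}
Two smooth projective varieties are \emph{symplectic deformation equivalent} if, under some diffeomorphism between them, their K\"ahler forms are joined by a path of symplectic forms.
\end{defn}

The first relation implies the second, and the second retains a good deal of algebraic geometry. Koll\'ar and Ruan proved that it preserves uniruledness (\cite{Kol}, \cite{Ruan}). Wu recently proved the following.

\begin{thm}[\cite{Wu}]
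A smooth projective variety which is symplectic deformation equivalent to a Fano manifold is rationally connected.
\end{thm}

We are concerned with a finiteness problem which belongs to the circle of questions discussed by Koll\'ar in \cite[Section 4]{Kol}.

\begin{ques}\label{ques}
Does a symplectic deformation class contain only finitely many deformation types of rationally connected varieties? Is this true at least for the class of a Fano manifold?
\end{ques}

There is some evidence for a positive answer. A smooth manifold with $b_2=1$ underlies only finitely many deformation types \cite{Kol}. Fano manifolds of a given dimension form finitely many families \cite{KMM}. For certain $\PP^1$-bundles over $\PP^2$, already the almost complex structure forces every K\"ahler structure to be such a bundle \cite{LP}.

In the other direction, Catanese \cite{Cat} showed that arbitrarily many deformation types of surfaces of general type can be symplectomorphic, although each class contains only finitely many. Schreieder and Tasin \cite{ST} found infinitely many deformation types on one smooth manifold. Those are distinguished by Chern numbers, so they are symplectically distinct.

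Our main result answers both parts of Question \ref{ques} in the negative.

\begin{thm}\label{thm:main}
There are a Fano manifold $X_0$, of dimension $446$ and Picard number $6$, and smooth projective rational varieties $X_1,X_2,\ldots$ with the following properties.
\begin{enumerate}
\item Every $X_k$ is symplectic deformation equivalent to $X_0$.
\item The cohomology of every $X_k$ is spanned by algebraic cycles.
\item Each deformation equivalence class contains $X_k$ for only finitely many $k$.
\end{enumerate}
\end{thm}

We have not tried to minimize the dimension. Combining the theorem with \cite{KMM}, we obtain:

\begin{cor}
There are infinitely many deformation types of projective manifolds which are symplectic deformation equivalent to one fixed Fano manifold, but are not deformation equivalent to any Fano manifold.
\end{cor}

Here is an outline of the proof. Glue two copies of a projective space $B$ along a union $Z$ of four linear subspaces. An element of $K_3(\CC)$ gives a topologically trivial vector bundle on the resulting singular variety. From this we get a bundle $E$ on $B$ with a symplectic form defined only along $Z$, and we blow up the locus of isotropic planes in $\Gr(2,E)$. The symplectic type of the resulting variety $X$ depends only on the topology of these data, by the argument of Thurston and Gompf (\cite{Thu}, \cite{Gom}).

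We have no geometric description of the degenerations of $X$. So we need an invariant which makes sense for all of them, and the Hodge structure of $X$ carries no information. Carlson, Clemens and Morgan \cite{CCM} showed that in such a situation the mixed Hodge structure on homotopy groups can still be useful. In the same spirit, we use the cohomology of the universal torsor of $X$. The construction is arranged so that a canonical quotient of this cohomology is an extension of Tate structures whose weights differ by $4$. Griffiths transversality makes such an extension constant in families, as in the rigidity of regulators (\cite{Bei84}, \cite{Bl}). Finally we recover the regulator of our element of $K_3(\CC)$ from the extension.

\textbf{Conventions.} Cohomology has rational coefficients. We say that a projective manifold is \emph{of Tate type} if $h^{p,q}=0$ for $p\neq q$. We use Saito's theory \cite{Sai} to know that maps built from the standard sheaf operations respect mixed Hodge structures. We write $\HH$ for absolute Hodge cohomology \cite{Bei86}. For any variety $M$ there is an exact sequence
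\begin{equation}\label{eq:abs}
0\to \Ext^1(\QQ,H^{m-1}(M)(j))\to \HH^m(M,\QQ(j))\to \Hom(\QQ,H^m(M)(j))\to 0,
\end{equation}
with $\Hom$ and $\Ext$ taken in mixed Hodge structures. Recall that $\Ext^1(\QQ,\QQ(2))=\CC/\QQ(2)$, which is a $\QQ$-vector space.

\section{Construction of the varieties}\label{sec:constr}

Throughout the paper we fix
\[
(d_0,d_1,d_2,d_3,d_4)=(27,9,7,5,3),\qquad n=100.
\]
Let $B=\PP^{50}$, with homogeneous coordinates $x=(x_0,\ldots,x_4)$, $x_i\in\CC^{d_i}$. For $1\le i\le 4$ put $Z_i=\{x_i=0\}$, and let $Z=Z_1\cup\dots\cup Z_4$. The ideal $I_Z$ is the product of the four ideals $I_{Z_i}$.

\subsection{A toric model}

In $B\times\CC$, blow up $Z_1\times 0$, and then in turn the strict transforms of $Z_2\times 0$, $Z_3\times0$ and $Z_4\times 0$. The result is a smooth toric variety. Its Cox coordinates \cite{Cox} are $z_i\in\CC^{d_i}$ for $0\le i\le4$, the equations $w_1,\ldots,w_4$ of the exceptional divisors, and the equation $u$ of the strict transform of $B\times 0$.

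The $i$-th blow up is the star subdivision of the cone with rays $\{u,z_i\}$. After the four subdivisions the primitive collections are
\[
\{u,z_i\}\ (1\le i\le 4),\qquad \{w_j,z_i\}\ (1\le i<j\le4),
\]
\[
\{z_0,w_1,\ldots,w_r,z_{r+1},\ldots,z_4\}\ (0\le r\le 4).\]
So the toric variety is $S/(\CC^*)^5$, where $S\subset\CC^{56}$ is the open set defined by two conditions:
\begin{itemize}
\item[(a)] if $z_i=0$ for some $i\geq 1$, then $u\ne0$ and $w_j\neq0$ for all $j>i$;
\item[(b)] $(z_0,w_1z_1,\ldots,w_4z_4)\neq0$.
\end{itemize}
The map to $B\times\CC$ is given by
\[
p=[z_0:w_1z_1:\cdots:w_4z_4],\qquad f=uw_1w_2w_3w_4 .
\]

\subsection{The varieties $X(V)$}

Let $D=B\cup_ZB$ be two copies of $B$ glued along $Z$. The folding map $\nu:D\to B$ is finite, so $D$ is projective. A vector bundle $V$ of rank $n$ on $D$ restricts to bundles $V'$, $V''$ on the two copies, which are identified along $Z$. Hence
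\[
E=V'\oplus (V'')^\vee
\]
is a bundle of rank $2n$ on $B$ with a nondegenerate skew form $\varphi$ on $E|_Z$.

\begin{defn}
Let $C_i\subset\Gr(2,E)$ be the variety of $\varphi$-isotropic planes over $Z_i$. Define $X(V)$ by blowing up $C_1$, and then in turn the strict transforms of $C_2,C_3,C_4$. Let $\pi:X(V)\to B$ be the projection. Put $X_0=X(\OO_D^n)$.
\end{defn}

Let $Y(E)\subset\Lambda^2E$ be the bundle of non-zero decomposable bivectors. It is a $\CC^*$-bundle over $\Gr(2,E)$. Over a small open set $O\subset B$, extend $\varphi$ to a nondegenerate holomorphic skew form. This gives a smooth map $Y(E)|_O\to O\times\CC$, and the inverse image of $Z_i\times0$ is the cone over $C_i$. Blowing up commutes with smooth base change, so $X(V)|_O$ is the quotient by $(\CC^*)^6$ of
\begin{equation}\label{eq:torsor}
T|_O=\{(s,y):\ s\in p^{-1}(O),\ y\in Y(E)_{p(s)},\ \varphi(y)=uw_1w_2w_3w_4\}.
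\end{equation}

It also follows that each center is a bundle of isotropic Grassmannians over a smooth projective toric variety. Thus $X(V)$ is smooth, projective and rational, of dimension $50+2(2n-2)=446$. By the Leray--Hirsch theorem and the blow up formula, its cohomology is spanned by algebraic cycles.

A basis of the Picard group consists of the hyperplane class $h$ of $B$, the Pl\"ucker class $\lambda$, and the exceptional classes $e_1,\ldots,e_4$. The spaces \eqref{eq:torsor} glue to the principal $(\CC^*)^6$-bundle $T\to X(V)$ attached to this basis, that is, to the universal torsor. The $w_i$ are global functions on $T$, while $u$ depends on the local extension of $\varphi$.

\subsection{The Fano member}

\begin{prop}\label{prop:fano}
$X_0$ is a Fano manifold.
\end{prop}

\begin{proof}
For $X_0$ we may use the standard form $\varphi_0$ on $\CC^{2n}$ over all of $B$. Then $u$ is a global section of $\lambda-\sum e_i$, and for $i\ge1$ the coordinates of $z_i$ are sections of $h-e_i$. For $1\le r\le4$ put
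\[
L_r=rh+\lambda-e_1-\dots-e_r .
\]
One can get sections of $L_r$ in two ways. Multiply a Pl\"ucker coordinate by one coordinate from each of $z_1,\ldots,z_r$; or multiply $uw_{r+1}\cdots w_4$ by a form of degree $r$ in $x$. By (a) these sections have no common zero. So $h,\lambda,L_1,\ldots,L_4$ is a basis of the Picard group consisting of nef classes.

The $i$-th center has codimension $d_i+1$. Therefore
\begin{align*}
-K_{X_0}&=51h+2n\lambda-9e_1-7e_2-5e_3-3e_4\\
&=27h+(2n-9)\lambda+2L_1+2L_2+2L_3+3L_4 .
\end{align*}
This class lies in the interior of the nef cone, so it is ample.
\end{proof}

\subsection{Symplectic equivalence}

\begin{prop}\label{prop:symp}
Suppose that $V$ is topologically trivial. Then $X(V)$ is symplectic deformation equivalent to $X_0$. The diffeomorphism $F:X(V)\to X_0$ can be chosen to come from a trivialization of $V$, and to lift to a diffeomorphism of universal torsors preserving $w_1,\ldots,w_4$.
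\end{prop}

\begin{proof}
Call a pair of smooth sections of $V'$ and $V''$ \emph{admissible} if, in local holomorphic frames of $V$ near points of $Z$, their difference has entries in $I_Z\cdot C^\infty$. Local holomorphic sections of $V$ are admissible, and admissible sections form a $C^\infty(B)$-module. A partition of unity on $B$ then shows that they are dense among continuous sections. So $V$ has a global frame of admissible sections. It induces a smooth complex linear trivialization $g:E\to B\times\CC^{2n}$ such that, locally,
\[
g^*\varphi_0-\varphi\in I_Z\cdot C^\infty(\Lambda^2E^\vee).
\]

On \eqref{eq:torsor} consider the map which fixes $z,w$ and sends
\begin{equation}\label{eq:F}
y\mapsto g(y),\qquad u\mapsto u+\frac{(g^*\varphi_0-\varphi)(y)}{w_1w_2w_3w_4}.
\end{equation}
Each generator of $I_Z$ is, up to a unit, a product of one coordinate from each of the vectors $x_i=w_iz_i$, $1\le i\le 4$. So the fraction is smooth, and it vanishes as soon as one of $z_1,\ldots,z_4$ does. Hence condition (a) is preserved.

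The inverse map has the same form. The maps on different charts agree where all $w_i\neq0$, hence everywhere. We obtain an equivariant diffeomorphism of universal torsors, and so a diffeomorphism $F:X(V)\to X_0$ over $B$. The formulas \eqref{eq:F} are holomorphic except for coefficients which are smooth functions on $B$. Therefore $dF$ is complex linear on $\ker d\pi$ at every point.

Identify the two manifolds by $F$. Let $\omega_0$, $\omega_1$, $\omega_B$ be K\"ahler forms on $X_0$, $X(V)$, $B$, and let $J$ be the complex structure of $X_0$. For $0\le t\le1$ the form $\omega_t=(1-t)\omega_0+t\omega_1$ satisfies $\omega_t(v,Jv)>0$ whenever $0\neq v\in\ker d\pi$. Moreover $\pi^*\omega_B(v,Jv)\geq0$, with equality only on $\ker d\pi$.

The unit tangent bundle is compact, so there is a constant $c>0$ such that $\omega_t+c\,\pi^*\omega_B$ tames $J$ for all $t$. This is a path of symplectic forms, and its endpoints are K\"ahler forms of $X_0$ and of $X(V)$.
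\end{proof}

\section{A deformation invariant}\label{sec:inv}

In this section $X$ is any projective manifold of Tate type which is diffeomorphic to $X_0$. Then $\operatorname{Pic}X=H^2(X,\ZZ)\cong\ZZ^6$. Let $T_X\to X$ be the universal torsor.

\begin{defn}
Let $N(X)$ be the quotient of $H^{4n+1}(T_X)$ by the span of all products
\[
\alpha\,\gamma_1\cdots\gamma_s,\qquad \alpha\in H^{m}(T_X),\quad m<58,\quad \gamma_i\in H^4(T_X),
\]
of total degree $4n+1$. It is a mixed Hodge structure.
\end{defn}

We will prove the following.

\begin{thm}\label{thm:rigid}
The mixed Hodge structure $N(X)$ is an extension
\[
0\to N_-(X)\to N(X)\to N_+(X)\to0,
\]
where $N_-(X)$ is a sum of copies of $\QQ(-2n-1)$ and $N_+(X)$ is a sum of copies of $\QQ(-2n-3)$. Parallel transport in a family of compact K\"ahler manifolds containing $X$ induces isomorphisms of these mixed Hodge structures.
\end{thm}

We denote the class of the extension by
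\[
e(X)\in\Ext^1(N_+(X),N_-(X)).
\]

\subsection{The weight filtration}

The Leray spectral sequence of $T_X\to X$ has
\[
E_2^{a,b}=H^a(X)\otimes\Lambda^bH^2(X),
\]
and this term is a pure Tate structure of weight $a+2b$. So the weight filtration on $H^*(T_X)$ is the Leray filtration, up to indexing. Since $a$ is even and $b\le6$, the only possible weights of $N(X)$ are $4n+2$, $4n+4$ and $4n+6$.

A diffeomorphism between two such manifolds lifts to their torus bundles. By naturality of the spectral sequence we get:

\begin{lem}\label{lem:top}
A diffeomorphism $X\to X'$ induces an isomorphism $N(X')\to N(X)$ of vector spaces which respects the weight filtrations. The induced map on the graded pieces depends only on the map $H^*(X')\to H^*(X)$.
\end{lem}

So it suffices to exclude the weight $4n+4$ for $X_0$.

\subsection{Cohomology of $S$}

Put $S_0=f^{-1}(0)\subset S$.

\begin{lem}\label{lem:S}
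\begin{enumerate}
\item $H^m(S)=0$ for $1\le m\le6$.
\item $H^m_{S_0}(S)$ vanishes for $m\le1$, and is pure of weight $2m-2$ for $2\le m\le6$.
\item If $m\geq58$ and $m\equiv1\pmod 4$, then $m+3$ is not a weight of $H^m(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
The complement of $S$ in $\CC^{56}$ has codimension $4$, which gives (1). Part (2) follows from (1), since $S\setminus S_0=(\CC^*)^5\times(\CC^{51}\setminus0)$.

For (3), let $S'\subset\CC^{56}$ be defined by (a) alone, and let $\Sigma=S'\setminus S$. The set $S'$ is the product of $\CC^{27}$ and an open subset of $\CC^{29}$. So $H^m(S')=0$ for $m\geq58$, and in this range $H^m(S)\cong H^{m+1}_\Sigma(S')$.

On $\Sigma$ we have $z_0=0$ and $w_iz_i=0$ for all $i\geq 1$. By (a), if $z_i=0$ with $i\ge1$, then $z_j=0$ for all $j>i$. Hence $\Sigma$ is stratified by the five sets
\[
\Sigma_r=\Sigma\cap\{z_1,\ldots,z_r\neq0,\ z_{r+1}=\dots=z_4=0\},\qquad 0\le r\le4 .
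\]
On $\Sigma_r$ we have $w_1=\dots=w_r=0$. For $r<4$, the coordinate $w_{r+1}$ is arbitrary and $u,w_{r+2},\ldots,w_4$ are non-zero. For $r=4$, the coordinate $u$ is arbitrary. So $\Sigma_r$ is the product of $\CC$ and four punctured vector spaces of odd dimension. Its codimension $d_0+r+d_{r+1}+\dots+d_4$ is also odd.

The non-trivial class of $\CC^d\setminus0$ has degree $2d-1$ and weight $2d$. The group $H^{m+1}_{\Sigma_r}$ is spanned by products of the Thom class with some number $t$ of such classes. The weight of such a product equals $m+1+t$, and it is congruent to $2(1+t)$ modulo $4$. So the weight $m+3$ can occur only if $t=2$ and $m+3\equiv2\pmod4$. This excludes $m\equiv 1 \pmod 4$.
\end{proof}

\subsection{The missing weight}

Let $G\subset\Lambda^2\CC^{2n}$ be the set of non-zero decomposable bivectors, and put $G_t=\{y\in G:\varphi_0(y)=t\}$. Let $\gamma$ be the second Chern class of the tautological plane bundle.

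The spaces $G$, $G_0$ and $G_1$ are quotients by $SL_2$ of spaces of $2$-frames. These frame spaces are homotopy equivalent to $U(2n)/U(2n-2)$, $Sp(n)/Sp(n-2)$ and $S^{4n-1}$ respectively. The standard computation gives
\begin{equation}\label{eq:G}
\begin{aligned}
H^*(G)&=\QQ[\gamma]/(\gamma^n)\otimes\Lambda(\theta),\\
H^*(G_0)&=\QQ[\gamma]/(\gamma^{n-1})\otimes\Lambda(\theta'),\\
H^*(G_1)&=\QQ[\gamma]/(\gamma^n).
\end{aligned}
\end{equation}
Here $\theta$ has degree $4n-3$ and weight $4n-2$, and $\theta'$ has degree $4n-1$ and weight $4n$.

To check the first two lines, let $s_i$ denote the complete symmetric polynomial of degree $i$ in two variables. In terms of Chern roots $t_1,t_2$, the relations in the cohomology of the Grassmannian are $s_{2n-1}(t_1,t_2)$ and $s_{2n}(t_1,t_2)$. Those of the isotropic Grassmannian are $s_{n-1}(t_1^2,t_2^2)$ and $s_n(t_1^2,t_2^2)$. Modulo $t_1+t_2$ these four polynomials are, up to non-zero factors, $0$, $\gamma^n$, $\gamma^{n-1}$ and $\gamma^n$.

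Write $T_0=T_{X_0}$. By \eqref{eq:torsor} we have $T_0=S\times_\CC G$, and the projection $q:T_0\to S$ is smooth. Put
\[
P^m=\bigoplus_{a=0}^{n-1}H^{m-4a}(S)(-2a),
\]
and map $P^m$ to $H^m(T_0)$ by $(\alpha_a)\mapsto\sum\gamma^aq^*\alpha_a$.

\begin{lem}\label{lem:T0}
The map $P^m\to H^m(T_0)$ is an isomorphism for $m<4n-3$. For $m=4n+1$, its kernel is pure of weight $4n+4$, and its cokernel has weights in $\{4n+2,4n+6\}$.
\end{lem}

\begin{proof}
Let $\mathcal{C}$ be the cone of the map $\bigoplus_{a<n}\QQ_S(-2a)[-4a]\to Rq_*\QQ$ given by the powers of $\gamma$. Over $S\setminus S_0$, the map $q$ is a product with fiber $G_1$. By \eqref{eq:G}, $\mathcal{C}$ is therefore supported on $S_0$. So $\mathcal{C}=i_*i^!\mathcal{C}$, where $i:S_0\to S$ is the inclusion.

Since $q$ is smooth and $q^{-1}(S_0)=S_0\times G_0$, we have $i^!Rq_*\QQ=i^!\QQ\otimes R\Gamma(G_0)$. Hence
\[
H^*(S,\mathcal{C})=H^*_{S_0}(S)\otimes H^*\Big(\operatorname{Cone}\big(\textstyle\bigoplus_{a<n}\QQ(-2a)[-4a]\to R\Gamma(G_0)\big)\Big).
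\]
By \eqref{eq:G}, the second factor has only two classes of degree at most $4n+1$. One has degree $4n-5$ and weight $4n-4$, and comes from the vanishing of $\gamma^{n-1}$. The other is $\theta'$.

Now apply Lemma \ref{lem:S}(2). We find that $H^m(S,\mathcal{C})=0$ for $m<4n-3$. The group $H^{4n}(S,\mathcal{C})$ has weight $8+(4n-4)$. The group $H^{4n+1}(S,\mathcal{C})$ has weights $10+(4n-4)$ and $2+4n$.
\end{proof}

In particular $H^4(T_0)=\QQ\gamma$, and $N(X_0)$ is the quotient of $H^{4n+1}(T_0)$ by the images of those summands $H^m(S)(-2a)$ of $P^{4n+1}$ for which $m<58$.

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The remaining summands of $P^{4n+1}$ have $m\geq58$ and $m=4n+1-4a\equiv1\pmod4$. The weight $4n+4$ in such a summand corresponds to the weight $m+3$ in $H^m(S)$, which does not occur by Lemma \ref{lem:S}(3). By Lemma \ref{lem:T0} it does not occur in the cokernel either. So $N(X_0)$ has no weight $4n+4$, and by Lemma \ref{lem:top} neither does $N(X)$. This proves the first statement.

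Consider a family of compact K\"ahler manifolds over a disc, with $X$ as one fiber. Hodge numbers are constant, so all fibers are of Tate type, and hence projective. All line bundles extend to the total space. So the universal torsors form a family, which is the complement of a relative normal crossing divisor in a $(\PP^1)^6$-bundle. Their cohomology is a variation of mixed Hodge structure \cite{SZ}, and so is the quotient $N$.

By the first statement, $F^{2n+3}N=F^{2n+2}N$, and this is the only non-trivial step of the Hodge filtration. Griffiths transversality gives
\[
\nabla F^{2n+3}N\subset F^{2n+2}N\otimes\Omega^1=F^{2n+3}N\otimes\Omega^1 .
\]
So the Hodge filtration is flat.
\end{proof}

\subsection{A linear form on $N(X_0)$}\label{sec:b}

Fix non-zero vectors $\epsilon_i\in\CC^{d_i}$ for $1\le i\le4$, and let
\[
W=\{u=0,\ z_i=\epsilon_i\ (1\le i\le4),\ (z_0,w_1,\ldots,w_4)\neq0\}\subset S .
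\]
Then $W\cong\CC^{31}\setminus0$. Its image $B'=p(W)$ is a linear space $\PP^{30}\subset B$, and $Z'=B'\cap Z$ is the union of the four hyperplanes $w_i=0$.

Project $P^{4n+1}$ to the summand with $a=n-15$, and restrict to $W$. This gives a morphism of mixed Hodge structures
\[
P^{4n+1}\to H^{61}(W)(30-2n)=\QQ(-2n-1).
\]
It kills the summands with $m<58$. For reasons of weight it also kills the kernel in Lemma \ref{lem:T0}. So it factors through the image of $P^{4n+1}$ in $N(X_0)$. We extend it to a linear form
\[
b:N(X_0)\to\QQ(-2n-1).
\]
Since $N_-(X_0)$ is a pure Tate structure of weight $4n+2$, the restriction of $b$ to it is a morphism of Hodge structures.

\section{Vector bundles from $K_3$}\label{sec:K3}

The odd cohomology of $D$ is $H^{\mathrm{odd}}(B,Z)$, where $B$ is the first copy. Restriction to $B'$ gives a morphism
\[
\rho:H^{57}(D)\to H^{57}(B',Z')=H^{57}_c\big((\CC^*)^3\times\CC^{27}\big)=\QQ(-27).
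\]
If $V$ is topologically trivial, then by \eqref{eq:abs} its Chern class $c_{29}(V)\in\HH^{58}(D,\QQ(29))$ lies in $\Ext^1(\QQ,H^{57}(D)(29))$. So $\rho_*c_{29}(V)$ is an element of $\CC/\QQ(2)$. Our goal in this section is the following.

\begin{prop}\label{prop:bundles}
There are a non-zero element $\xi\in\CC/\QQ(2)$ and topologically trivial algebraic vector bundles $V_k$ of rank $n$ on $D$, for $k\geq0$, such that $V_0=\OO_D^n$ and $\rho_*c_{29}(V_k)=k\xi$.
\end{prop}

We first show that rank is no obstacle.

\begin{lem}\label{lem:rank}
On a connected projective variety of dimension $d$, every class in $K_0$ of rank at least $2d$ is the class of a vector bundle.
\end{lem}

\begin{proof}
Every vector bundle is a quotient of a sum of line bundles. So any class can be written as $[\mathcal{F}]-\sum[\mathcal{L}_i]$, with $\mathcal{F}$ a vector bundle and the $\mathcal{L}_i$ line bundles. By induction it suffices to represent $[\mathcal{F}]-[\mathcal{L}]$ when $\mathcal{F}$ has rank at least $2d+1$.

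Take $m\gg0$ and general maps $\mathcal{F}\to\OO(m)^{d+1}$ and $\mathcal{L}\to\OO(m)^{d+1}$. Their degeneracy loci have codimension at least $d+1$, so they are empty. The kernel of the first map and the cokernel of the second are therefore vector bundles, and their direct sum has class $[\mathcal{F}]-[\mathcal{L}]$.
\end{proof}

We also need three standard facts.
\begin{itemize}
\item The $K$-theory of possibly singular varieties satisfies excision and Mayer--Vietoris for Zariski open sets \cite{TT}.
\item The Chern character $\ch:K_m\to\bigoplus_j\HH^{2j-m}(\,\cdot\,,\QQ(j))$ is compatible with supports, with products and with Mayer--Vietoris boundary maps (\cite{Gil}, \cite{Bei86}).
\item The regulator $\reg=\ch_2:K_3(\CC)\to\CC/\QQ(2)$ is non-zero (\cite{Bor}, \cite{Bl}, \cite{Bur}).
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:bundles}]
Let $D_i=\nu^{-1}(B\setminus Z_i)$ and $D^\circ=D_1\cup\dots\cup D_4$. The intersection $D_{1234}$ of these four open sets is a disjoint union of two copies of $B\setminus Z$. Let $1'$ be the indicator function of the first copy. The iterated Mayer--Vietoris boundary gives maps
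\[
\partial:K_3(D_{1234})\to K_0(D^\circ),\qquad \partial:\HH^m(D_{1234},\QQ(j))\to\HH^{m+3}(D^\circ,\QQ(j)).
\]

Choose $\alpha\in K_3(\CC)$ with $\reg(\alpha)\neq0$. The closed subset $\{x_0=0\}$ of $D$ is contained in $D^\circ$. Multiply $\partial(\alpha\cdot1')$ by the class of the Koszul complex of $x_0$. The product has support in $\{x_0=0\}$, so by excision it defines a class $\kappa\in K_0(D)$.

The Chern character of the Koszul complex begins with the Thom class $\mathrm{Th}$ of $\{x_0=0\}$, which has degree $54$. The only non-zero component of $\ch(\alpha)$ is $\reg(\alpha)$. So $\ch(\kappa)$ is a multiple of $\reg(\alpha)$, and it vanishes in Betti cohomology. Moreover $\ch_j(\kappa)=0$ for $j<29$, and
\[
\ch_{29}(\kappa)=\pm\reg(\alpha)\cdot\tau,\qquad \tau=\mathrm{Th}\cup\partial(1')\in\HH^{57}(D,\QQ(27)).
\]

We claim that $\rho$ is non-zero on the Betti class of $\tau$. The linear space $B'\cap\{x_0=0\}$ is a $\PP^3$ with coordinates $w_i$. Its moment map, taken on both copies, sends $\nu^{-1}(\PP^3)$ to the double of the $3$-simplex along its boundary, which is a $3$-sphere.

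Our cover is pulled back from the cover of this sphere by the sets where one barycentric coordinate is positive. All intersections of these sets are contractible, except the fourfold one, which consists of two balls. So $\partial(1')$ is the pull-back of a generator of $H^3$ of the sphere. The moment map has a continuous section, so this pull-back generates
\[
H^3(\nu^{-1}(\PP^3))=H^3_c((\CC^*)^3).
\]
Its product with $\mathrm{Th}$ therefore generates $H_c^{57}((\CC^*)^3\times\CC^{27})$. This proves the claim.

Replace $\kappa$ by a positive multiple which vanishes in topological $K$-theory. By Lemma \ref{lem:rank} there is a vector bundle $V_k$ of class $n+k\kappa$, and we take $V_0$ to be trivial. Topologically $V_k$ is stably trivial of rank $n\geq\dim D$, hence trivial. Its lower Chern classes vanish, so $c_{29}(V_k)=28!\,k\ch_{29}(\kappa)$. Take $\xi=28!\,\rho_*\ch_{29}(\kappa)$.
\end{proof}

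\section{Computation of the invariant}\label{sec:comp}

For a topologically trivial bundle $V$, we identify $N_\pm(X(V))$ with $N_\pm=N_\pm(X_0)$ by means of the diffeomorphism $F$ of Proposition \ref{prop:symp}. The key point is the following formula.

\begin{thm}\label{thm:formula}
There are a morphism $\Theta:\QQ(-2n-3)\to N_+$ and a non-zero rational number $c$, both independent of $V$, such that
\[
b_*\Theta^*e(X(V))=c\cdot\rho_*c_{29}(V)\quad\text{in }\CC/\QQ(2).
\]
\end{thm}

\subsection{Chern classes as extension classes}

Let $\mathcal{E}$ be a vector bundle of rank $2n$ on a connected projective variety $M$. Then $Y(\mathcal{E})\to M$ has fiber $G$, and the class $\gamma$ is defined on all of $Y(\mathcal{E})$.

\begin{lem}\label{lem:ext}
If $\mathcal{E}$ is topologically trivial, there is an exact sequence
\[
0\to\bigoplus_{a<n}H^{4n-3-4a}(M)\,\gamma^a\to H^{4n-3}(Y(\mathcal{E}))\to\QQ(1-2n)\to0,
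\]
whose last map is restriction to a fiber. For a universal normalization of $\theta$, the $a$-th component of its extension class is $(-1)^ac_{2n-1-2a}(\mathcal{E})$.
\end{lem}

\begin{proof}
For arbitrary $\mathcal{E}$, the powers of $\gamma$ give a map of complexes of mixed Hodge structures
\[
\bigoplus_{a<n}R\Gamma(M)(-2a)[-4a]\to R\Gamma(Y(\mathcal{E})).
\]
By \eqref{eq:G}, the lowest cohomology group of its cone is $\QQ\theta=\QQ(1-2n)$, in degree $4n-3$. The boundary map of the cone therefore gives classes
\[
\delta_a\in\HH^{2j}(M,\QQ(j)),\qquad j=2n-1-2a,
\]
which are compatible with pull-back. If they vanish in Betti cohomology, then we get the stated exact sequence, and its extension class is $(\delta_a)$. It remains to identify $\delta_a$.

The bundle $\mathcal{E}$ is a twist of a globally generated bundle, so it is pulled back from the product of a Grassmannian and a projective space. On that product, $\HH^{2j}(\QQ(j))$ equals Betti cohomology. Hence it suffices to compute $\delta_a$ topologically, for the universal bundle on $BGL_{2n}$.

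There $\sum\delta_a\gamma^a$ spans the kernel of
\[
\bigoplus_{a<n}H^{4n-2-4a}(BGL_{2n})\,\gamma^a\to H^{4n-2}(Y(\mathcal{E})).
\]
On $Y(\mathcal{E})$ the tautological plane bundle $\mathcal{A}$ has total Chern class $1+\gamma$, and $\mathcal{E}/\mathcal{A}$ has rank $2n-2$. So the kernel contains the non-zero element
\[
c_{2n-1}(\mathcal{E}-\mathcal{A})=\sum_{a<n}(-1)^ac_{2n-1-2a}(\mathcal{E})\,\gamma^a .
\]
We normalize $\theta$ so that the two elements agree.
\end{proof}

\subsection{From the double to the torsor}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
On $D$ consider the bundle
\[
\mathcal{E}=V\oplus\nu^*(V'')^\vee .
\]
The bundle $V''$ is topologically trivial on a projective space, so its Chern classes vanish in $\HH$. Hence $c_j(\mathcal{E})=c_j(V)$ for all $j$.

On the first copy of $B$ the bundle $\mathcal{E}$ is $E$. On the second copy it is $V''\oplus(V'')^\vee$, which has a global symplectic form extending $\varphi$. Let $Y''\subset Y(\mathcal{E})$ be the set of isotropic bivectors over the second copy. Topologically $Y''$ is $B\times G_0$. By \eqref{eq:G} we have $H^{4n-3}(Y'')=0$, and $H^{4n-4}(Y'')$ is spanned by monomials in $h$ and $\gamma$, which extend to $Y(\mathcal{E})$. Therefore
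\[
H^{4n-3}(Y(\mathcal{E}),Y'')\cong H^{4n-3}(Y(\mathcal{E})).
\]

Let $T$ be the universal torsor of $X(V)$, and put $T_w=\{w_1w_2w_3w_4=0\}$. By \eqref{eq:torsor}, the map $T\to Y(E)\subset Y(\mathcal{E})$ sends $T_w$ to isotropic bivectors over $Z$, hence into $Y''$. The units $w_i$ on $T\setminus T_w$ define a class
\[
\Omega=d\log w_1\wedge\dots\wedge d\log w_4\in H^4(T\setminus T_w)(4).
\]
The ring $H^*(T\setminus T_w)$ acts on $H^*(T,T_w)=H^*(T,j_!\QQ)$, where $j$ is the open inclusion. So we get a morphism of mixed Hodge structures
\[
\Phi:H^{4n-3}(Y(\mathcal{E}))(-4)\to H^{4n-3}(T,T_w)(-4)\xrightarrow{\ \cup\,\Omega\ }H^{4n+1}(T,T_w)\to N(X(V)).
\]
As a linear map, $\Phi$ is defined by topology alone. By Proposition \ref{prop:symp}, the trivialization of $V$ identifies it with the same map for the trivial bundle.

Let $L=\bigoplus_{a<n}H^{4n-3-4a}(D)\gamma^a$ be the subobject in Lemma \ref{lem:ext}. Since $D$ is projective, $L(-4)$ has weights at most $4n+5$. So $\Phi$ maps $L(-4)$ into $N_-$, and induces a morphism
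\[
\Theta:\QQ(-2n-3)\to N_+
\]
on the quotients. Neither $\Phi|_L$ nor $\Theta$ depends on $V$. Let $\delta$ be the extension class of Lemma \ref{lem:ext}. Since $\Phi$ is a morphism of extensions,
\begin{equation}\label{eq:push}
\Theta^*e(X(V))=(\Phi|_L)_*\delta .
\end{equation}

It remains to find $b\circ\Phi|_L$, and we may do this on $X_0$. Put $S_w=\{w_1w_2w_3w_4=0\}\subset S$. For $\alpha\in H^{\mathrm{odd}}(D)=H^{\mathrm{odd}}(B,Z)$, let $\sigma(\alpha)\in H^*(S)$ be the image of the class $p^*\alpha\cup\Omega\in H^*(S,S_w)$. Then
\[
\Phi(\alpha\gamma^a)=\gamma^aq^*\sigma(\alpha).
\]
By the definition of $b$ in Section \ref{sec:b}, this is killed by $b$ unless $a=n-15$. In that case $\alpha$ has degree $57$, and the value of $b$ is $\sigma(\alpha)|_W$. This is the image of $\rho(\alpha)$ under
\begin{equation}\label{eq:sphere}
H^{57}(B',Z')\xrightarrow{\ p^*\ }H^{57}(W,W\cap S_w)\xrightarrow{\ \cup\,\Omega\ }H^{61}(W)(4).
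\end{equation}

The map \eqref{eq:sphere} is an isomorphism. To see this, restrict to the unit sphere of $W$. The part of the sphere where all $w_i\neq0$ is diffeomorphic to $(S^1)^4\times\RR^{57}$, where the circle factors are the arguments of the $w_i$. Its quotient by the diagonal circle is $B'\setminus Z'$. A generator of $H_c^{57}(B'\setminus Z')$ pulls back to a generator of $H^{57}_c(\RR^{57})$. Its product with $\Omega$ has non-zero integral over the sphere.

So $b\circ\Phi|_L$ is a fixed non-zero multiple of $\rho$ on the summand $a=n-15$, and it vanishes on the other summands. For this value of $a$ we have $2n-1-2a=29$. The theorem now follows from \eqref{eq:push} and Lemma \ref{lem:ext}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X_k=X(V_k)$, with $V_k$ as in Proposition \ref{prop:bundles}. Everything except (3) was proved in Section \ref{sec:constr}. Identify $H^*(X_k,\ZZ)$ with $H^*(X_0,\ZZ)$ by the diffeomorphism of Proposition \ref{prop:symp}. This identification respects $c_1$. By Theorem \ref{thm:formula},
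\[
b_*\Theta^*e(X_k)=ck\xi .
\]
Since $c\xi$ is a non-zero element of a $\QQ$-vector space, the classes $e(X_k)\in\Ext^1(N_+,N_-)$ are pairwise distinct.

Let $\Gamma$ be the group of automorphisms of the graded ring $H^*(X_0,\ZZ)/\text{torsion}$ which fix $c_1$. The class $c_1$ is ample and $X_0$ is of Tate type. So the Lefschetz decomposition for $c_1$ and the Hodge--Riemann relations give a $\Gamma$-invariant positive definite form on this lattice. Hence $\Gamma$ is finite.

Suppose that one deformation equivalence class contains $X_k$ for infinitely many $k$. Join each of these varieties to a fixed one among them by a chain of families. Parallel transport along each chain gives an element of $\Gamma$, and two of these elements must agree. So there are $k\neq l$ and a chain of families from $X_k$ to $X_l$ which induces the identity on cohomology.

By Lemma \ref{lem:top} this chain induces the identity on $N_+$ and $N_-$. By Theorem \ref{thm:rigid} it induces an isomorphism of mixed Hodge structures $N(X_k)\cong N(X_l)$. Therefore $e(X_k)=e(X_l)$, a contradiction.
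\end{proof}

\end{document}
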